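\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{On the growth of denominators of generalized and vector-valued modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Calegari, Dimitrov and Tang proved that integral Fourier coefficients force a generalized, noncongruence or vector-valued modular form to be modular on a congruence subgroup. We show that, when all cusps are taken into account, the conclusion survives exponential growth of the denominators, at an explicit rate that is independent of the dimension, the weight and the coefficient field. If the Fourier exponents have denominators prime to a prime $\ell$, then the denominators of a noncongruence vector-valued form grow at a rate of at least $\ell^{6/(\ell-1)}e^{-2\pi/\ell}$. For $\ell=3$ this is $3.32\ldots$, and an example shows that it cannot be raised above $16$. We also prove an inequality governing the distribution of the denominators among the cusps, which contains the unbounded denominators theorem. The proofs use neither holonomy bounds nor Nevanlinna theory.
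\end{abstract}

\section{Introduction}

Write $\Gamma_1=SL_2(\Z)$, $T=\mat1101$, and $q=e^{2\pi i\tau}$ for $\tau$ in the upper half-plane $\HH$. By a \emph{vector-valued modular form} of weight $k\in\Z$ and \emph{period} $N$ we mean a column $F=(f_1,\dots,f_d)^t$ of linearly independent holomorphic functions on $\HH$ such that
$$F|_k\gamma=\rho(\gamma)F\qquad(\gamma\in\Gamma_1)$$
for a representation $\rho:\Gamma_1\to GL_d(\C)$, and such that each $f_i$ is a Laurent series in $q^{1/N}$. Thus $\rho(T)^N=1$, but $\rho$ need not be unitary or of finite image. We call $F$ \emph{classical} if $\ker\rho$ is a congruence subgroup.

\medskip
The translates of a modular form on a subgroup of finite index span the components of such an $F$. So do the translates of a \emph{parabolic generalized modular function} (PGMF) in the sense of Knopp and Mason \cite{KnM}. This is a holomorphic function on $\HH$, meromorphic at the cusps, which transforms by a character that is trivial on the parabolic elements of trace $2$.

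\medskip
With applications to rational conformal field theory in mind, Kohnen and Mason \cite{KoM1} conjectured that a normalized PGMF with integral coefficients has a character of finite order. In \cite{KoM2} they proved several cases, assuming only that the coefficients are rational and $p$-integral for almost all $p$. The underlying question goes back to Atkin and Swinnerton-Dyer \cite{ASD}: how large must the denominators of a form be if it is not classical?

\medskip
Calegari, Dimitrov and Tang \cite{CDT} proved that the denominators are unbounded, which settled the conjecture. Guo \cite{G} recently made their proof quantitative. For a noncongruence form whose cusp widths divide $N$, he obtained exponential growth with exponent $\gg_\epsilon N^{-2-\epsilon}$. As he points out, the substitution $\tau\mapsto m\tau$ shows that no bound better than a multiple of $1/N$ can hold for the expansion at a single cusp.

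\medskip
We show here that a much stronger statement holds when all cusps, or all components, are considered together. The exponent is then bounded below by an explicit number that depends only on the \emph{least prime not dividing $N$}. In particular it is at least $(6-o(1))\log\log N/\log N$, and it exceeds $\log 2$ unless $30030$ divides $N$. For subgroups of finite index we prove a finer inequality involving the individual cusps, which also gives a new proof of the unbounded denominators theorem.

\medskip
The proof compares $F(\tau)$ with $F(\tau+N/\ell)$, where $\ell\nmid N$ is prime. The matrix carrying one to the other continues $\ell$-adically far beyond the unit $q$-disc, into the supersingular region of the curve $X_0(\ell^2)$, and this curve does not depend on $F$. If the denominators are small, a criterion of P\'olya--Bertrandias type shows that the matrix is a rational function on the curve. It follows that $\rho$ extends to $SL_2(\Z[1/\ell])$.

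\medskip
Several of the tools have a history. Criteria of the kind we use are due to Cantor \cite{Ca}, Harbater \cite{H} and Bost--Chambert-Loir \cite{BCL}; we include a proof of the variant we need. The $\ell$-adic estimates belong to Dwork's theory of generic radii of convergence \cite{DGS}. Feeding a congruence at one prime into a rationality criterion is reminiscent of \cite{Di}. The use of $SL_2(\Z[1/\ell])$ in this subject goes back to Serre's letter in \cite{Th}, and is also central in \cite{CDT}.

\medskip
Section 2 states the results. Section 3 proves Theorem \ref{main} and its Corollary, and Section 4 treats subgroups of finite index.

\section{Statement of results}

Let $K\subset\C$ be a number field. For a place $v$ of $K$ above $p\le\infty$, let $|\cdot|_v$ extend the usual absolute value of $\Q_p$, and put $\omega_v=[K_v:\Q_p]/[K:\Q]$. For a Laurent series $f=\sum a(m)q^m$ in $q^{1/N}$ over $K$ and a finite place $v$, define
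$$\delta_v(f)=\limsup_{m\to\infty}\frac1m\log\max(1,|a(m)|_v),\qquad
\delta(f)=\sum_{v\nmid\infty}\omega_v\delta_v(f).$$
For a vector put $\delta_v(F)=\max_i\delta_v(f_i)$ and $\delta(F)=\sum_{v\nmid\infty}\omega_v\delta_v(F)$. The quantity $\delta$ does not depend on the choice of $K$. If $D$ is a positive integer and the numbers $D^{[m]}a(m)$ have bounded denominators, then $\delta(f)\le\log D$. For a prime $\ell$ set
$$\kappa_\ell=\frac{6\log\ell}{\ell-1},\qquad c_\ell=\kappa_\ell-\frac{2\pi}{\ell}.$$

\begin{thm}\label{main}
Let $F$ be a vector-valued modular form of period $N$ whose Fourier coefficients lie in a number field and are $p$-integral for almost all primes $p$. If $F$ is not classical, then
$$\delta(F)\ge c_\ell\qquad\mbox{for every prime }\ell\nmid N.$$
\end{thm}

One has $c_\ell>2(\log\ell)/\ell$ for all $\ell$, and $c_\ell\sim6(\log\ell)/\ell$. The first values, rounded down, are
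$$\begin{array}{c|cccccc}
\ell&2&3&5&7&11&13\\ \hline
e^{c_\ell}&2.76&3.32&3.18&2.85&2.38&2.22
\end{array}$$
The least prime not dividing $N$ is at most $(1+o(1))\log N$, which gives the bound quoted in the Introduction.

\medskip
To see that the constant cannot be improved by much, consider $(\eta(2\tau)/\eta(\tau))^{3/2}$. Its translates are constant multiples of
$$q^{1/16}\prod_{n\ge1}(1+q^n)^{3/2},\qquad q^{-1/32}\prod_{n\ge1}(1\pm q^{n-1/2})^{3/2}.$$
These form a vector of period $32$ with $\delta=\log16$. It is not classical, since its denominators are unbounded. Hence the optimal value of $e^{c_3}$ lies between $3.32$ and $16$. We do not know whether $c_\ell$ can be replaced by an absolute constant.

\begin{cor}\label{gmf}
Let $f\ne0$ be a PGMF on a subgroup of finite index that contains all conjugates of $T^N$. Suppose that at each cusp the expansion $\sum a(m)q^m$ of $f$, scaled to have leading coefficient $1$, is defined over a number field. Then $f$ is a modular function on a congruence subgroup in each of the following cases:
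\begin{itemize}
\item[(a)] at every cusp the $a(m)$ have bounded denominators;
\item[(b)] at every cusp the $2^{[m]}a(m)$ have bounded denominators, and $30030\nmid N$;
\item[(c)] at every cusp the $3^{[m]}a(m)$ have bounded denominators, and $15\nmid N$.
\end{itemize}
\end{cor}

Case (a) is known from \cite{CDT}. Our second theorem describes how the denominators are shared among the cusps. Modular forms are allowed to have poles at the cusps.

\begin{thm}\label{cusps}
Let $f$ be a modular form of weight $k\in\Z$ with algebraic Fourier coefficients on a subgroup $\Gamma\subset\Gamma_1$ of finite index $\mu$. Assume that $f$ is not modular on any congruence subgroup. Let $\ell\ge5$ be a prime not dividing the index of the normal core of $\Gamma$ in $\Gamma_1$. Then
$$\frac1\mu\sum_{\gamma\in\Gamma\backslash\Gamma_1}\frac1{\delta(f|_k\gamma)+2\pi/\ell}\ \le\ \frac{\ell-1}{6\log\ell}.$$
\end{thm}

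Thus the mean of the $\delta(f|_k\gamma)$ is at least $c_\ell$. Moreover, for $0<\theta<1$, at most a proportion $\theta$ of them are below $\theta\kappa_\ell-2\pi/\ell$. If $f$ had bounded denominators, the term $\gamma=1$ alone would give $\log\ell<\pi\mu/3$ for all large primes $\ell$. This recovers the unbounded denominators theorem over any number field. (For one prescribed cusp, the resulting numerical bound is weaker than Guo's.)

\section{Proof of Theorem \ref{main}}

Fix $\ell\nmid N$, write $\kappa=\kappa_\ell$ and $\zeta=e^{2\pi i/\ell}$, and assume that $\delta(F)<c_\ell$. We shall show that $F$ is classical. We enlarge $K$ whenever convenient.

\medskip
We may assume that $k=0$. Indeed, take one of $\Gamma(3),\Gamma(4)$ whose level is prime to $\ell$, and a non-zero form $g$ of weight $-k$ on it with algebraic coefficients. All translates of $g$ have bounded denominators (\cite{Sh}, Theorem 3.52). A maximal linearly independent set of products $f_i\cdot(g|_{-k}\gamma)$ is a vector-valued form of weight $0$ and period prime to $\ell$, and its $\delta$ is at most $\delta(F)$. If it is classical, so is $F$.

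Put $M=2$ if $\ell$ is odd and $M=3$ if $\ell=2$. We may also assume that $M\mid N$.

\medskip
The derivation $\partial=(E_4E_6/\Delta)\,q\frac{d}{dq}$ commutes with the action of $\Gamma_1$ in weight $0$. Hence the Wronskian matrix
$$W=(F,\partial F,\dots,\partial^{d-1}F)$$
satisfies $W\circ\gamma=\rho(\gamma)W$, and $\det W\ne0$. Since $\rho(-1)=1$, we have $(\det\rho)^6=1$. So $h=(\det W)^6$ is a non-zero element of $K[j]$. The entries of $W^*=hW^{-1}$ are polynomials in those of $W$. Therefore $W$ and $W^*$ have $v$-integral coefficients for almost all $v$, and for each finite $v$ they converge on $0<|q|_v<e^{-\delta_v(F)}$.

\begin{lemma}\label{arch}
For every embedding $\sigma:K\to\C$, the conjugate series $W^\sigma$ converges on $\HH$.
\end{lemma}
\begin{pf}
Let $\lambda$ be Legendre's function. The matrix $A=W^{-1}\,dW/d\lambda$ is $\Gamma(2)$-invariant, so its entries lie in $K(\lambda)$. At each $\lambda_0\in\C\setminus\{0,1\}$, the system $dZ/d\lambda=ZA$ has a solution with entries in $\C[[\lambda-\lambda_0]]$ and non-zero determinant, namely $W$. Extending $\sigma$ to an automorphism of $\C$, we see that the system with matrix $A^\sigma$ has the same property. At $\lambda=0$ it has the Puiseux solution $W^\sigma$.

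A point at which there is a full set of formal Puiseux solutions is at worst a regular singular point, so these solutions converge. Thus $W^\sigma$ converges near the cusp and continues holomorphically to the simply connected domain $\HH$. Being periodic, it is represented there by its Fourier series.
\end{pf}

For $a\in\mathbb F_\ell$ choose an integer $\tilde a\equiv a\pmod\ell$ divisible by $N$, with $\tilde0=0$. Our main objects are the matrices
$$P_b(\tau)=W^*(\tau)\,W(\tau+\tilde b/\ell)\qquad(b\in\mathbb F_\ell^*).\leqno(1)$$
They are invariant under $T$, so their entries lie in $K((q))$.

\medskip
We next describe the curve on which they will turn out to live. The matrices $\alpha_a=\mat1{\tilde a}0\ell$ $(a\in\mathbb F_\ell)$ and $\alpha_\infty=\mat\ell001$ represent the integer matrices of determinant $\ell$ modulo left multiplication by $\Gamma_1$. Right multiplication gives the usual doubly transitive action $a\mapsto a\gamma$ of $\Gamma_1$ on $\mathbb F_\ell\cup\{\infty\}$.

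Let $\Gamma^*$ be the stabilizer of the ordered pair $(0,1)$. Let $X$ be its complete modular curve over $K$, which is isomorphic to $X_0(\ell^2)$. We use the variable $z=\ell\tau$ for $X$, so that $q=e^{2\pi iz/\ell}$. A function $\varphi$ on $X$ is the same thing as a family $\varphi_{a,b}(z)$, indexed by the pairs $a\ne b$, with
$$\varphi_{0,1}=\varphi,\qquad \varphi_{a,b}\circ\gamma=\varphi_{a\gamma,b\gamma}.$$
The cusps of $X$ are the $T$-orbits of pairs. There are $\ell-1$ \emph{inner} cusps $(0,b)$, $b\in\mathbb F_\ell^*$, and two \emph{outer} cusps $(0,\infty)$ and $(\infty,0)$. At each of them $q$ is a local parameter.

\begin{lemma}\label{group}
Suppose that there is a matrix of rational functions on $X$ whose expansion at each inner cusp $(0,b)$ is $P_b$. Then $F$ is classical.
\end{lemma}
\begin{pf}
We use two known facts.
\begin{itemize}
\item $SL_2(\Z[1/\ell])$ is the amalgam of $\Gamma_1$ and $\alpha_0\Gamma_1\alpha_0^{-1}$ along their intersection $\Gamma_0(\ell)$ (Ihara; see \cite{Se2}, II.1.4).
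\item Every normal subgroup of $SL_2(\Z[1/\ell])$ not contained in $\{\pm1\}$ contains a principal congruence subgroup (\cite{Me}, \cite{Se1}).
\end{itemize}
Since $\rho(T^N)=1$, it is therefore enough to find a representation of $\alpha_0\Gamma_1\alpha_0^{-1}$ that agrees with $\rho$ on $\Gamma_0(\ell)$.

\medskip
Put $W_a=W\circ\alpha_a$. Dividing the given matrix by the function $h\circ\alpha_0$ on $X$, we obtain meromorphic matrices $\Pi_{a,b}(z)$ with $\Pi_{a,b}\circ\gamma=\Pi_{a\gamma,b\gamma}$ and $\Pi_{0,b}=W_0^{-1}W_b$ for $b\in\mathbb F_\ell^*$. Set $\Pi_{a,a}=1$. Applying $T^{\tilde a}$ gives
$$\Pi_{a,b}=W_a^{-1}W_b\qquad(a,b\ne\infty).\leqno(2)$$

Let $\ell$ be odd. Any three indices can be moved away from $\infty$ simultaneously, so (2) gives $\Pi_{a,b}\Pi_{b,c}=\Pi_{a,c}$ for all $a,b,c$. For $\gamma\in\Gamma_1$ define $\rho'(\gamma)$ by
$$\rho'(\gamma)W_0=(W_0\circ\gamma)\,\Pi_{0\gamma,0}.\leqno(3)$$
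This matrix is constant. Indeed, choose $\gamma'$ with $0\gamma\gamma'\ne\infty$ and $0\gamma'\ne\infty$. By (2),
$$\rho'(\gamma)\circ\gamma'=\big[(W_0\circ\gamma\gamma')W_{0\gamma\gamma'}^{-1}\big]\,\big[W_{0\gamma'}(W_0\circ\gamma')^{-1}\big],$$
and both brackets are values of $\rho$.

Composing (3) with an arbitrary $\gamma'$ and multiplying on the right by $\Pi_{0\gamma',0}$ gives $\rho'(\gamma)\rho'(\gamma')=\rho'(\gamma\gamma')$. If $0\gamma=0$, then $\rho'(\gamma)=\rho(\alpha_0\gamma\alpha_0^{-1})$. So $\alpha_0\gamma\alpha_0^{-1}\mapsto\rho'(\gamma)$ is the required representation.

\medskip
For $\ell=2$ we argue with generators (compare the presentations in \cite{Su}). Put $A=\mat1{1/2}01$ and $B=\mat10{-2}1$. Modulo $\pm1$, the group $\alpha_0\Gamma_1\alpha_0^{-1}$ has generators $A,B$ and defining relations $ABA=BAB$, $(AB)^3=1$. Its subgroup $\Gamma_0(2)$ is generated by $A^2=T$ and $B$.

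The matrices $a=\rho(T)^{(1-N)/2}$ and $b=\rho(B)$ have odd order, and $a^2=\rho(T)$. The function $W(\tau)^{-1}W(A^N\tau)$ is invariant under $\alpha_0\Gamma^*\alpha_0^{-1}=\Gamma_0(4)$, which contains $B^2$. Hence $\rho(A^NB^2A^{-N})=b^2$, that is, $\rho(AB^2A^{-1})=ab^2a^{-1}$. The identities $(A^2B)^2=-1$ and $(AB^2A^{-1})A^2B^2=-1$ now give $(a^2b)^2=(ab^2)^2=1$. By conjugation, $(aba)^2=(bab)^2=1$.

It follows that $w=(ab)^3=(aba)(bab)$ has inverse $(ba)^3$, so conjugation by $a$ or by $b$ inverts $w$. As $a$ and $b$ have odd order, $w^2=1$ and $w$ commutes with both. Then $a'=wa$ satisfies $a'ba'=ba'b$. So $a'$ is conjugate to $b$ and has odd order, which forces $w=1$. Thus $A\mapsto a$, $B\mapsto b$ is the required representation.
\end{pf}

We turn to the $\ell$-adic continuation of (1). Until the end of Lemma \ref{schwarz}, $v$ is a place above $\ell$ and $|\cdot|=|\cdot|_v$. The norm of a matrix is the largest norm of an entry.

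Let $x$ be a Hauptmodul of $\Gamma(M)$ with
$$j=\frac{256(x^2-x+1)^3}{Q^2},\quad Q=x^2-x\qquad(M=2),$$
$$j=\frac{27x^3(x^3+8)^3}{Q^3},\quad Q=x^3-1\qquad(M=3).$$
The cusps of $\Gamma(M)$ are $x=\infty$ and the zeros of $Q$. Their number $c$ is $3$ or $4$, and in both cases
$$\frac{c-2}{cM}=\frac16.\leqno(4)$$
Since $v\nmid M$, the cusps are distinct modulo $v$, and $|j|\le1$ holds exactly when $|Q|=1$. At a cusp $x_0$ we use the coordinate $y=x-x_0$, or $y=1/x$ if $x_0=\infty$. It is a $v$-integral power series in $q^{1/M}$ whose leading coefficient is a unit.

\medskip
Consider the matrices
$$G_n=Q^n\,W^*\,\frac1{n!}\frac{d^nW}{dx^n}\qquad(n\ge0).$$
They are $\Gamma(M)$-invariant and holomorphic on $\HH$, so their entries lie in $K[x,1/Q]$. For $\gamma\in\Gamma_1$, the matrix $G_n\circ\gamma$ is given by the same formula, with the same $W$ and $W^*$, but with $x\circ\gamma$ in place of $x$. Thus the single expansion of $W$ controls $G_n$ at all $c$ cusps.

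\begin{lemma}\label{growth}
Let $0<r<e^{-\delta_v(F)}$, and put $J=\max(1,|j|)$ and $u=\max(1,|x|)^{c-2}$. There are constants $C$ and $e_0$ such that, at every point other than a cusp and for all $n$,
$$|G_n|\le C\,J^{e_0}\,u^n\,\max\big(1,(rJ)^{-1}\big)^{n/6}.$$
\end{lemma}
\begin{pf}
At any cusp, the entries of $W$ are series in the powers $y^\beta$ with $\beta\in\frac MN\Z\subset\Z_\ell$. They converge for $0<|y|\le r^{1/M}$. The operator $\frac{y^n}{n!}\frac{d^n}{dy^n}$ multiplies $y^\beta$ by $\binom\beta n\in\Z_\ell$. At $x=\infty$, the operator $\frac{x^n}{n!}\frac{d^n}{dx^n}$ multiplies it by $\binom{-\beta}n\in\Z_\ell$.

Put $\tilde G_n=G_n$ at a finite cusp and $\tilde G_n=y^{(c-2)n}G_n$ at $\infty$. It follows that $\tilde G_n$ has a pole of order at most $e_0$, and has norm at most $C_1$ on the circle $|y|=r^{1/M}$. Here $e_0$ and $C_1$ are independent of $n$.

Hence each entry $H$ of $Q^{e_0}G_n$ is a polynomial in $x$ of degree at most $D=(c-2)n+ce_0$. Suppose $H\neq0$, and let $\|H\|$ be the largest absolute value of a coefficient. Rescale $H$ to have norm $1$ and reduce it modulo $v$. The result is a non-zero binary form of degree $D$, so at one of the $c$ cusps it vanishes to order at most $D/c$. At that cusp the expansion of $H$ in $y$ (of $y^DH$, if the cusp is $\infty$) has a coefficient of index at most $D/c$ and of absolute value $\|H\|$. So $\|H\|\,r^{D/(cM)}\le C_1$, and by (4),
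$$\|H\|\le C_2\,r^{-n/6}.$$

This proves the Lemma where $|j|\le1$. On the residue disc of a cusp we have $J=|y|^{-M}$. There $y^{e_0}\tilde G_n$ is a power series, bounded by $C_1$ for $|y|^M\le r$ and by $C_2r^{-n/6}$ for $|y|<1$. The logarithm of its norm on a circle is a convex function of the logarithm of the radius, and this gives the stated bound.
\end{pf}

The region of continuation is described by the following modular unit on $X$:
$$t=\frac{\Delta(z)^2}{\Delta(\alpha_0z)\,\Delta(\alpha_1z)}.$$
In $t_{a,b}$, a finite index $a$ contributes the factor $\Delta(\alpha_az)$ to the denominator, and the index $\infty$ contributes $\ell^{12}\Delta(\ell z)$. So, up to units of $\Z[\zeta][[q]]$,
$$t=q^{2(\ell-1)}\ \mbox{ at the inner cusps},\qquad
\ell^{12}t=q^{-(\ell-1)^2}\ \mbox{ at the outer cusps}.\leqno(5)$$
For a rational multiple $s$ of $\log\ell$, let $\DD(s)$ be the affinoid in $X$ defined by
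$$|t|\le e^{2(\ell-1)s}.$$
Note that $e^{2(\ell-1)\kappa}=\ell^{12}$ and $|1-\zeta|=e^{-\kappa/6}$.

\begin{lemma}\label{cont}
Let $s<\kappa-\delta_v(F)$. For all large integers $e_1$ there is a matrix of analytic functions on $\DD(s)$ whose expansion at each inner cusp $(0,b)$ is $t^{e_1}P_b$.
\end{lemma}
\begin{pf}
Let $X_M$ be the curve of $\Gamma^*\cap\Gamma(M)$. It is enough to construct such a matrix on the preimage of $\DD(s)$ in $X_M$, for we can then average over the Galois group of $X_M\to X$. Choose $0<r<e^{-\delta_v(F)}$ with $s<\kappa+\log r$.

On $X_M$ we have the functions $x_1=x\circ\alpha_0$ and $x_2=x\circ\alpha_1$. We consider the Taylor series
$$S=\sum_{n\ge0}G_n(x_1)\left(\frac{x_2-x_1}{Q(x_1)}\right)^n.$$
Let $J$ and $u$ be as in Lemma \ref{growth}, evaluated at $x_1$, and put
$$\varepsilon=\frac{u\,|x_2-x_1|}{|Q(x_1)|}.$$

\emph{Expansions.} A cusp of $X_M$ above $(0,b)$ is represented by some $\gamma\in\Gamma_1$ with $\alpha_0\gamma=\gamma_1\alpha_0$ and $\alpha_1\gamma=\gamma_2\alpha_b$, where $\gamma_1,\gamma_2\in\Gamma_1$. All $\alpha_a$ with $a\ne\infty$ are congruent modulo $M$, so $\gamma_1\equiv\gamma_2\pmod M$. The expansions of $x_1$ and $x_2$ at this cusp are therefore
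$$(x\circ\gamma_1)(\tau)\qquad\mbox{and}\qquad(x\circ\gamma_1)(\tau+\tilde b/\ell).$$
The shift by $\tilde b/\ell$ multiplies $q^{1/N}$ by an $\ell$-th root of unity. Writing $y_1,y_2$ for the corresponding expansions of the coordinate $y$, we get
$$x_2\equiv x_1,\qquad y_2/y_1\equiv1\pmod{1-\zeta}.\leqno(6)$$

\emph{Points with $|j(z)|>1$.} By Tate uniformization, these fill out the open unit discs about the cusps of $X_M$, with coordinate $q^{1/M}$. By (5), the discs above outer cusps do not meet the preimage of $\DD(s)$. At a point of this preimage in one of the other discs, $J^{-1}=|q|\le e^s$. Also $\varepsilon=|y_2/y_1-1|\le e^{-\kappa/6}$ by (6).

\medskip
\emph{Points with $|j(z)|\le1$.} Here $J=u=|Q(x_1)|=1$, because $j\circ\alpha_0$ is integral over $\Z[j]$. The function
$$\frac{(x_2-x_1)^{12(\ell-1)}}{\ell^{12}\,t}$$
is holomorphic on $\HH$. By (5) and (6), it has $v$-integral expansions at all cusps. Its characteristic polynomial over $K[j(z)]$ thus has $v$-integral coefficients, so the function has absolute value at most $1$ at the points in question. Above $\DD(s)$ this gives
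$$\varepsilon\le|\ell^{12}t|^{1/(12(\ell-1))}\le e^{(s-\kappa)/6}.$$

In both cases
$$\varepsilon\,\max\big(1,(rJ)^{-1}\big)^{1/6}\le\max\big(e^{-\kappa},\,e^{s-\kappa}/r\big)^{1/6}<1.$$
For large $e_1$, the function $|t|^{e_1}J^{e_0}$ is bounded above $\DD(s)$. By Lemma \ref{growth}, the terms of $t^{e_1}S$ are then regular there, and their sum converges uniformly.

\medskip
It remains to identify $S$ near a cusp above $(0,b)$. For $\beta\in\frac MN\Z$, the shift by $\tilde b/\ell$ multiplies $y_1^\beta$ by the unique $N$-th root of $(y_2/y_1)^{N\beta}$ that is congruent to $1$ modulo $1-\zeta$. This root is given by the binomial series. So Taylor's formula in the variable $x$ computes the shift of each $y_1^\beta$.

On a small circle, the $n$-th term of Taylor's formula is an operator of norm at most $|1-\zeta|^n$, and the shift is an isometry. The formula therefore also computes the shift of $W$. Hence $S=W^*(\tau)W(\tau+\tilde b/\ell)=P_b$.
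\end{pf}

From now on, $\|\psi\|$ denotes the supremum of $|\psi|$ on its domain.

\begin{lemma}\label{schwarz}
There is a constant $C=C(s)$ with the following property. If $\psi$ is analytic on $\DD(s)$ and is $O(q^n)$ at every inner cusp, then at each inner cusp its coefficient of $q^n$ has absolute value at most $Ce^{-ns}\|\psi\|$.
\end{lemma}
\begin{pf}
For $s<0$ this is Cauchy's inequality on the disc $|q|\le e^s$. Let $s\ge0$ and $n'=[n/(2\ell-2)]$. By (5), $\psi/t^{n'}$ is analytic on $\DD(s)$. Since $t$ is a finite map from $\DD(s)$ onto a closed disc, an analytic function on $\DD(s)$ attains its maximum at a point where $|t|$ is maximal. Hence
$$\|\psi/t^{n'}\|\le e^{-2(\ell-1)sn'}\|\psi\|.$$
The domain $\DD(s)$ contains the open unit disc about each inner cusp, so this number bounds all coefficients of $\psi/t^{n'}$. As $t$ has integral coefficients there, it also bounds those of $\psi$.
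\end{pf}

We now give the rationality criterion, in a form that will serve for Theorem \ref{cusps} as well. Let $Y$ be a smooth projective geometrically connected curve over $K$. Let $U\subset Y$ be an affine open subset and $Z\subset U(K)$ a finite non-empty set. For each $y\in Z$, suppose we are given a formal parameter $z_y$ at $y$, a series $\varphi_y\in K[[z_y]]$, and a real number $m_y>0$.

By a \emph{domain} at $v$ we mean an affinoid in $U$ over $K_v$ if $v$ is finite, and a finite disjoint union of closed discs in $U(\C)$ if $v$ is infinite. In both cases it is required to be a neighbourhood of $Z$.

\begin{lemma}\label{rat}
Let $s_{v,y}$ be real numbers, zero for almost all $v$. Assume the following.
\begin{itemize}
\item[(i)] For almost all $v$ the $\varphi_y$ are $v$-integral. So is the expansion in $z_y$ of some rational function with a simple zero at $y$, chosen independently of $v$.
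\item[(ii)] For every $v$ and every $\epsilon>0$, there is a domain $\DD$ at $v$ carrying an analytic function with expansions $\varphi_y$, and a constant $C$, with the following property. If $\psi$ is analytic on $\DD$, $n\ge0$ is real, and ${\rm ord}_y\psi\ge nm_y$ for all $y\in Z$, then at each $y$ with $nm_y\in\Z$ the coefficient of $z_y^{nm_y}$ in $\psi$ has absolute value at most $Ce^{-n(s_{v,y}-\epsilon)}\|\psi\|$.
\item[(iii)] $\sum_v\omega_vs_{v,y}>0$ for every $y\in Z$.
\end{itemize}
Then the $\varphi_y$ are the expansions of a single rational function on $Y$.
\end{lemma}
\begin{pf}
Fix $y_0\in Z$. As $U\times U$ is affine, there is a rational function $\KK$ on it whose only pole is a simple pole along the diagonal, with non-zero residue at $(y_0,y_0)$. For $y,y'\in Z$ form the power series
$$\Phi=\big(\varphi_y(z_y)-\varphi_{y'}(z'_{y'})\big)\,\KK\ \in\ K[[z_y,z'_{y'}]].$$
Their coefficients make up an infinite matrix, whose rows and columns are indexed by the pairs $a=(y,i)$ with $y\in Z$ and $i\ge0$. Put $n_a=i/m_y$ and $y(a)=y$. Order the indices by increasing $n_a$, breaking ties arbitrarily. We claim that the matrix has finite rank.

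\medskip
By (i), after spreading out $U$, $Z$ and $\KK$ over a ring of $S$-integers, the entries are $v$-integral for almost all $v$. Let $\Sigma$ be a finite set containing the exceptional places, the infinite places, and the places with some $s_{v,y}\ne0$. Choose $\epsilon,\epsilon'>0$ with
$$\sum_{v\in\Sigma}\omega_v(s_{v,y}-\epsilon)\ge\epsilon'\qquad(y\in Z).$$

Let $v\in\Sigma$, and take $\DD$ as in (ii). Then $\Phi$ is analytic on $\DD\times\DD$, because its first factor vanishes on the diagonal. Let $L_a$ be the functional that extracts the coefficient of index $a$ from an analytic function on $\DD$. By (ii), its norm on the common kernel of the earlier functionals is at most
$$B_{v,a}=Ce^{-n_a(s_{v,y(a)}-\epsilon)}.$$
The Hahn--Banach theorem holds over $\C$ and over each non-archimedean $K_v$. So we can add to $L_a$ a linear combination of earlier functionals to obtain a functional $L_a'$ of norm at most $B_{v,a}$. Applying such functionals in the two variables in turn gives
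$$|(L'_a\otimes L'_b)\Phi|_v\le B_{v,a}B_{v,b}\|\Phi\|.\leqno(7)$$

Consider an initial square block of the matrix, of rank $R$. Select those rows of the block that are not linear combinations of earlier rows, and select columns in the same way. The resulting $R\times R$ minor is a non-zero element of $K$. It is unchanged when the $L_a$ are replaced by the $L_a'$, since each selected row or column then changes by a combination of earlier selected ones. By (7) and the product formula,
$$0\le O\big(R\log(2R)\big)-\epsilon'\Big(\sum_{\rm rows}n_a+\sum_{\rm columns}n_b\Big).$$
Each sum runs over $R$ distinct indices, so it is $\gg R^2$ for large $R$. Thus $R$ is bounded, which proves the claim.

\medskip
Expand $\KK$ in the second variable at $y_0$, as $\sum_i\KK_i\cdot(z'_{y_0})^i$ with $\KK_i\in K(Y)$. The function $\KK_i$ has a pole of exact order $i+1$ at $y_0$, so the $\KK_i$ are linearly independent. The column $(y_0,i)$ lists the coefficients of the series $\varphi_y\KK_i-H_i$ $(y\in Z)$, where $H_i\in K(Y)$ does not depend on $y$. Take a non-trivial linear relation among these columns, with coefficients $\xi_i$. Then $\varphi_y=\sum\xi_iH_i/\sum\xi_i\KK_i$ for every $y$.
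\end{pf}

We apply Lemma \ref{rat} to $Y=X$. Take for $U$ the complement of the outer cusps, and for $Z$ the set of inner cusps, with $z_y=q$ and $m_y=1$. The $\varphi_y$ are the entries in a fixed position of the matrices $t^{e_1}P_b$, with $e_1$ large. Condition (i) holds, with $1/j(\tau)$ as the rational function. We check (ii) place by place.

\begin{itemize}
\item Let $v$ be infinite. The $\Gamma_1$-translates of the region ${\rm Im}\,z>1$ are disjoint. So the discs $|q|<e^{-2\pi/\ell}$ are embedded in $X$ and disjoint. The $\varphi_y$ converge on them by Lemma \ref{arch}. Cauchy's inequality gives (ii) with $s_{v,y}=-2\pi/\ell$.
\item Let $v\nmid\ell$ be finite. The open unit discs about the cusps are embedded and disjoint, and the $\varphi_y$ converge for $|q|_v<e^{-\delta_v(F)}$. This gives $s_{v,y}=-\delta_v(F)$.
\item Let $v\mid\ell$. Lemmas \ref{cont} and \ref{schwarz} give $s_{v,y}=\kappa-\delta_v(F)$.
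\end{itemize}
Therefore
$$\sum_v\omega_vs_{v,y}=\kappa-\frac{2\pi}\ell-\delta(F)>0.$$
So the $P_b$ are the expansions of a rational matrix on $X$, and $F$ is classical by Lemma \ref{group}. Theorem \ref{main} is proved.

\bigskip
For Corollary \ref{thm2}, note that the normalized translates of $f$ are finite in number and are Laurent series in $q^{1/N}$. A maximal linearly independent subset of them is a vector-valued form $F$ of weight $0$ and period $N$.

In case (a), $\delta(F)=0$, which is less than every $c_\ell$. In case (b), $\delta(F)\le\log2<c_\ell$ for all $\ell\le13$, and one of these primes does not divide $N$. In case (c), $\delta(F)\le\log3<\min(c_3,c_5)$, and $3$ or $5$ does not divide $N$. So $F$ is classical in each case.

\section{Modular forms on noncongruence subgroups}

We now prove Theorem \ref{cusps}. The idea is to apply Lemma \ref{rat} on a covering of $X$, giving more weight to the cusps where the denominators are small.

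\medskip
Dividing $f$ by $\eta^{2k}$ does not change the numbers $\delta(f|_k\gamma)$, and $\eta^2$ has a character of order $12$. Since $\ell\ge5$, we may thus assume that $k=0$. We may also replace $\Gamma$ by the full stabilizer of $f$, as this leaves the average unchanged.

The function $f$ is algebraic over $\C(j)$ and has algebraic coefficients, so it is algebraic over $\overline\Q(j)$. Hence its conjugates $f\circ\gamma$ have coefficients in a number field $K$. By Eisenstein's theorem these coefficients are $p$-integral for almost all $p$.

The curve $Y_0$ of $\Gamma$ has function field $K(j,f)$. For a cusp $y$ of $Y_0$, let $w_y$ be its width, and let $f_y\in K((q^{1/w_y}))$ be an expansion of $f$ there. Put
$$m_y=\frac{w_y}{\delta(f_y)+2\pi/\ell},\qquad \nu=\frac1\mu\sum_ym_y.$$
Then $\sum w_y=\mu$, and $\nu$ is the left side of the inequality in Theorem \ref{cusps}. We assume that $\kappa\nu>1$ and show that $f$ is modular on a congruence subgroup.

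\medskip
Let $v\mid\ell$. The points $0,1728,\infty$ are distinct modulo $v$, and the monodromy group of $Y_0$ over the $j$-line has order prime to $\ell$. Such a covering has good reduction (\cite{Gr}, Exp. XIII; see also \cite{Be}). Precisely, after enlarging $K$, the normalization $\mathcal Y$ of the projective $j$-line over $\mathcal O_v$ in $Y_0$ is smooth and proper. The cusps are disjoint sections of $\mathcal Y$, with completed local rings $\mathcal O_v[[q^{1/w_y}]]$. In particular $\delta_v(f_y)=0$ for all $y$.

\medskip
Let $F$ be a maximal linearly independent set of translates of $f$. It has a period $N$ prime to $\ell$, and $\delta_v(F)=0$ for $v\mid\ell$. We use the notation of Section 3 for this $F$.

Let $Y$ be the normalized fibre product of $Y_0$ and $X$ over the $j$-line, where $X$ maps to the $j$-line by $j\circ\alpha_0$. The group $\alpha_0\Gamma^*\alpha_0^{-1}$ contains $\Gamma(\ell^2)$. The group $\Gamma$ contains $T^N$ and its transpose, so it maps onto $SL_2(\Z/\ell^2)$. Therefore $Y$ is geometrically connected.

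Let $Z$ be the set of points $(y,b)$ of $Y$ above the inner cusps, with parameters $q^{1/w_y}$ and weights $m_y$. Let $U$ be the complement of the points above the outer cusps.

\medskip
The row $\mathbf f=(f,\partial f,\dots,\partial^{d-1}f)$ consists of rational functions on $Y_0$ with poles only at the cusps. Its expansion $\mathbf f_y$ is a constant linear combination of the rows of $W$. So by (1),
$$\mathbf f_y(\tau)\,P_b(\tau)=h(\tau)\,\mathbf f_y(\tau+\tilde b/\ell).\leqno(8)$$
We apply Lemma \ref{rat} to each entry of $t^{e_1}\mathbf f_yP_b$, with $e_1$ large. Condition (i) follows from Eisenstein's theorem.

\medskip
At places $v\nmid\ell$ we use the right side of (8). It involves only $f_y$ and forms of level one.

For infinite $v$, the conjugate of $Y$ is again the curve of a subgroup of $\Gamma_1$ in the variable $z$. As before, we get $s_{v,(y,b)}=-(2\pi/\ell)\,m_y/w_y$.

For finite $v\nmid\ell$, the series $f_y$ maps the disc $|q|_v<e^{-\delta_v(f_y)}$, with coordinate $q^{1/w_y}$, analytically into $Y$. These discs are embedded and disjoint. Indeed, $Y\to X$ is \'etale over the punctured unit discs, and distinct branches of an \'etale covering do not meet. This gives $s_{v,(y,b)}=-\delta_v(f_y)\,m_y/w_y$.

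By the choice of $m_y$, and including the infinite places in the sum,
$$\sum_{v\nmid\ell}\omega_vs_{v,(y,b)}=-1.\leqno(9)$$

At $v\mid\ell$ we use the left side of (8). Let $0<s<\kappa$, and let $\DD$ be the preimage of $\DD(s)$ in $Y$. By Lemma \ref{cont}, our series are the expansions of an analytic function on $\DD$. By good reduction, $\DD$ contains the open unit disc about each point of $Z$. So the proof of Lemma \ref{schwarz} applies to $\DD$ without change.

Let $\psi$ be analytic on $\DD$, and suppose it vanishes to order at least $n_y=\lceil nm_y\rceil$ at each $(y,b)$. Fix a cusp $y_0$ with $nm_{y_0}\in\Z$. With $g$ the genus of $Y_0$, put
$$n^*=\Big[\frac1\mu\Big(\sum_yn_y-2g\Big)\Big]=n\nu+O(1).$$
Bounded values of $n$ can be absorbed into the constant in (ii), so we may assume that $n^*\ge0$.

The divisor $\sum_y(n_y-n^*w_y)\,y$ has degree at least $2g$. By the Riemann--Roch theorem on the special fibre, the associated line bundle on $\mathcal Y$ is generated by its global sections. Choose a section $E$ that generates it along $y_0$. Then $\psi E$ is analytic on $\DD$ and is $O(q^{n^*})$ at every point of $Z$. At $(y_0,b)$, its coefficient of $q^{n^*}$ is a unit times the coefficient of $q^{n_{y_0}/w_{y_0}}$ in $\psi$.

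At the points of $\DD$ where $|t|$ is maximal we have $1<|t|<\ell^{12}$. By (5) these points lie outside the discs about the cusps, so $|E|\le1$ there. Hence $\|\psi E\|\le\|\psi\|$. Lemma \ref{schwarz} now bounds the coefficient in question by $Ce^{-n\nu s}\|\psi\|$. Letting $s$ approach $\kappa$, we obtain (ii) with $s_{v,(y,b)}=\kappa\nu$.

\medskip
By (9), condition (iii) is our assumption $\kappa\nu>1$. So there is a row $\mathbf g$ of rational functions on $Y$ such that, for each inner cusp $(0,b)$,
$$\mathbf g=\mathbf f\,P_b\qquad\mbox{in }K(Y)\otimes_{K(X)}K((q)).$$
The entries of $\mathbf f$ are linearly independent over $K(X)$, because $W$ is invertible and its rows are conjugates of $\mathbf f$. Complete them to a basis of $K(Y)$ over $K(X)$, and write the entries of $\mathbf g$ in this basis. Comparing coordinates shows that the $P_b$ are the expansions of a single rational matrix on $X$. By Lemma \ref{group}, $F$ is classical, so $f$ is modular on a congruence subgroup. This proves Theorem \ref{cusps}.

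\begin{thebibliography}{KoM2}

\bibitem[ASD]{ASD} A. O. L. Atkin and H. P. F. Swinnerton-Dyer, Modular forms on noncongruence subgroups, Proc. Sympos. Pure Math. 19 (1971), 1--25.

\bibitem[Be]{Be} S. Beckmann, Ramified primes in the field of moduli of branched coverings of curves, J. Algebra 125 (1989), 236--255.

\bibitem[BCL]{BCL} J.-B. Bost and A. Chambert-Loir, Analytic curves in algebraic varieties over number fields, Progr. Math. 269 (2009), 69--124.

\bibitem[CDT]{CDT} F. Calegari, V. Dimitrov and Y. Tang, The unbounded denominators conjecture, J. Amer. Math. Soc. 38 (2025), 627--702.

\bibitem[Ca]{Ca} D. G. Cantor, On an extension of the definition of transfinite diameter and some applications, J. Reine Angew. Math. 316 (1980), 160--207.

\bibitem[Di]{Di} V. Dimitrov, A proof of the Schinzel--Zassenhaus conjecture on polynomials, arXiv:1912.12545.

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto and F. Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies 133, Princeton, 1994.

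\bibitem[Gr]{Gr} A. Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem[G]{G} E. Guo, Quantitativity in the unbounded denominators conjecture, arXiv:2612.00929.

\bibitem[H]{H} D. Harbater, Galois covers of an arithmetic surface, Amer. J. Math. 110 (1988), 849--885.

\bibitem[KnM]{KnM} M. Knopp and G. Mason, Generalized modular forms, J. Number Theory 99 (2003), 1--28.

\bibitem[KoM1]{KoM1} W. Kohnen and G. Mason, On generalized modular forms and their applications, Nagoya Math. J. 192 (2008), 119--136.

\bibitem[KoM2]{KoM2} W. Kohnen and G. Mason, On the canonical decomposition of generalized modular functions, arXiv preprint, 2010.

\bibitem[Me]{Me} J. Mennicke, On Ihara's modular group, Invent. Math. 4 (1967), 202--228.

\bibitem[Se1]{Se1} J.-P. Serre, Le probl\`eme des groupes de congruence pour $SL_2$, Ann. of Math. 92 (1970), 489--527.

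\bibitem[Se2]{Se2} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Sh]{Sh} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton, 1971.

\bibitem[Su]{Su} J. G. Sunday, Presentations of the groups $SL(2,m)$ and $PSL(2,m)$, Canad. J. Math. 24 (1972), 1129--1131.

\bibitem[Th]{Th} J. G. Thompson, Hecke operators and noncongruence subgroups (with a letter from J.-P. Serre), in: \emph{Group theory (Singapore, 1987)}, de Gruyter, 1989, 215--224.

\end{thebibliography}
\end{document}
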